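\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\title[Generalised pairs on smooth varieties]{Minimal log discrepancies of generalised pairs on smooth varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
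\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\begin{abstract}
We prove the ACC for minimal log discrepancies of generalised pairs on smooth varieties of any fixed dimension, with no bound on the degree of the boundary or the nef part. It follows from the existence of a computing divisor of bounded discrepancy. The main step is a boundedness theorem for nef Cartier divisors over a formal disc.
\end{abstract}

\maketitle

\section*{Introduction}
A generalised pair, in the sense of Birkar and Zhang \cite{BZ16}, carries a nef divisor on a birational model in addition to a boundary. This structure appears on the base of a fibration through the canonical bundle formula. Chen, Gongyo and Nakamura \cite{CGN21} studied Shokurov's conjecture \cite{S96} on the ascending chain condition (ACC) in this setting, where it is again one of the two conjectures on singularities to which the termination of flips is reduced.

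\begin{conjecture*}
Fix a positive integer $n$ and a set $I$ of positive real numbers which satisfies the descending chain condition \textup{(}DCC\textup{)}. Then the minimal log discrepancies of $n$-dimensional generalised pairs with coefficients in $I$ satisfy the ACC.
\end{conjecture*}

They proved it for surfaces, and for a finite set $I$ under a bound on Cartier indices, extending Nakamura's theorem \cite{N16}. Chen and Lin \cite{CL26} recently treated every dimension when the variety, the boundary and the nef part all have bounded degree, as well as usual pairs on bounded threefolds. For usual pairs on smooth threefolds, Kawakita \cite{K23} proved the ACC together with the conjecture of Musta\c{t}\u{a} and Nakamura \cite{MN18} that some computing divisor has bounded discrepancy. We settle the conjecture above on smooth varieties.

\begin{theorem*}[see Theorem \ref{thm:main} and Corollary \ref{cor:acc}]
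Fix $n$ and $I$ as in the conjecture. There exists an integer $l$ with the following property. If $(X,B+\mathbf{M})$ is a generalised log canonical pair with coefficients in $I$ on a smooth variety of dimension $n$, and $x\in X$ is a closed point, then some divisor $E$ with centre $x$ satisfies
\begin{align*}
a_E(X,B+\mathbf{M})=\mld_x(X,B+\mathbf{M}),\qquad a_E(X)\le l.
\end{align*}
In particular these minimal log discrepancies satisfy the ACC.
\end{theorem*}

The obstacle specific to generalised pairs is that a nef divisor need not be semi-ample. It is therefore not given by equations, and there is no evident parameter space in which to take a generic limit as in \cite{dFEM10}, \cite{dFM09}. Approximation by ideals does not help, since it destroys the DCC (Remark \ref{rmk:approx}). We construct a parameter space after restricting to a family over a formal disc. Theorem \ref{thm:tame} says that a nef Cartier divisor of bounded degree on a model of $(\bP^1)^r$ over the disc is, up to a bounded multiple, a difference of two ideals of bounded degree, however large its vertical multiplicities are. This is a relative counterpart of Birkar's descent of nef divisors to bounded models \cite{B21}. Our proof goes by induction through families of rational curves, a method used for resolution by Bogomolov and Pantev \cite{BP96}.

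Given a computing divisor of large discrepancy, we regard its generic arc as an arc in a toroidal family over this parameter space. We move one of its intersections with the boundary away from the centre. The semi-continuity of the dimension of jet schemes, used for log discrepancies by Ein, Musta\c{t}\u{a} and Yasuda \cite{EMY03}, then produces a computing divisor of smaller discrepancy. This step needs the smoothness of $X$, and we make no claim about singular varieties.

The ground field $k$ is algebraically closed of characteristic zero.

\section{Boundedness problem}
We first express generalised pairs on a smooth variety $X$ by functions of valuations. A \textit{divisorial valuation} is $v=q\ord_E$, where $q$ is a positive integer and $E$ is a prime divisor on a normal birational model $Y$ of $X$. We set $a_E(X):=1+\ord_EK_{Y/X}$ and $A(v):=qa_E(X)$. For an ideal $\fa$, we write $\ord_\fa$ for the function $v\mapsto v(\fa)$.

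\begin{definition}
A \textit{nef order} on $X$ is a function $\varphi(v)=v(D)$ of divisorial valuations, where $D$ is an effective Cartier divisor on a normal variety projective and birational over $X$, and $-D$ is nef over $X$.
\end{definition}

For nef orders $\varphi_j$ and positive real numbers $e_j$, we put $\varphi=\sum_je_j\varphi_j$ and
\begin{align*}
a_v(X,\varphi):=A(v)-\varphi(v),\qquad a_E(X,\varphi):=a_{\ord_E}(X,\varphi).
\end{align*}
We say that $(X,\varphi)$ is \textit{log canonical} (\textit{lc}) if all these numbers are non-negative. The \textit{minimal log discrepancy} $\mld_x(X,\varphi)$ is then the minimum of $a_E(X,\varphi)$ over all $E$ with centre $x$. It is attained on a log resolution, and is at most $\dim X$.

A generalised pair $(X,B+\mathbf{M})$ with coefficients in $I$ consists of $B=\sum_jb_jB_j$ and $\mathbf{M}=\sum_j\mu_jM_j$ with $b_j,\mu_j\in I$. Here the $B_j$ are prime divisors on $X$, and the $M_j$ are Cartier divisors on a projective birational model $\pi\colon Y\to X$ which are nef over $X$. The divisors $\pi^*B_j$ define nef orders. So do the divisors $\pi^*\pi_*M_j-M_j$, which are Cartier as $X$ is smooth and are effective by the negativity lemma. If $\varphi$ is their combination with the coefficients $b_j,\mu_j$, then $a_E(X,B+\mathbf{M})=a_E(X,\varphi)$ by definition.

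\begin{lemma}\label{lem:order}
\begin{enumerate}
\item\label{itm:min}
The minimum of two nef orders is a nef order.
\item\label{itm:positive}
A nef order which is positive at one valuation with centre $x$ is at least one at every such valuation.
\item\label{itm:ideal}
Let $X$ be affine. A function $\varphi\ge0$ is a nef order if and only if there exist non-zero ideals $\fa,\fb,\fd$ such that $\varphi=\ord_\fa-\ord_\fb$ and, for every positive integer $q$, some positive integral multiple of $q\varphi+\ord_\fd$ is the order of an ideal.
\end{enumerate}
\end{lemma}

\begin{proof}
For (\ref{itm:min}), take a model on which $\cO(-D_1)+\cO(-D_2)$ is invertible. It is a quotient of $\cO(-D_1)\oplus\cO(-D_2)$, so it is relatively nef. The assertion (\ref{itm:positive}) follows from \cite[Lemma 3.39(2)]{KM98}.

For (\ref{itm:ideal}), write the model carrying $D$ as the blow-up along an ideal $\fd$, with exceptional Cartier divisor $\Theta$. Then $-qD-\Theta$ is relatively ample, and $-D-l\Theta$ is globally generated for large $l$. This gives the ideals. Conversely, on a normal model where $\fa,\fb,\fd$ are invertible, $-qD-\Theta$ is relatively nef for all $q$, and hence so is $-D$.
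\end{proof}

Our main result is the following. Its proof is given in Section \ref{sec:smooth}.

\begin{theorem}\label{thm:main}
Fix a positive integer $n$ and a DCC set $I$ of positive real numbers. There exists an integer $l$ with the following property. Let $x$ be a closed point of a smooth variety $X$ of dimension $n$, and let $\varphi=\sum_je_j\varphi_j$ with nef orders $\varphi_j$ and $e_j\in I$. If $(X,\varphi)$ is lc, then $\mld_x(X,\varphi)$ is computed by a divisor $E$ such that $a_E(X)\le l$.
\end{theorem}

\begin{corollary}\label{cor:acc}
The numbers $\mld_x(X,\varphi)$ in Theorem \textup{\ref{thm:main}} satisfy the ACC.
\end{corollary}

\begin{proof}
Each of them is obtained from a positive integer at most $l$ by subtracting a finite sum of elements of $I$. These sums satisfy the DCC.
\end{proof}

It also follows that a truncation of bounded order determines the minimal log discrepancy.

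\begin{corollary}
Take an integer $l'>l/\min I$. Let $\varphi=\sum_je_j\varphi_j$ and $\varphi'=\sum_je_j\varphi'_j$ both be lc as in Theorem \textup{\ref{thm:main}}. If $\min\{\varphi_j,l'\ord_{\fm_x}\}=\min\{\varphi'_j,l'\ord_{\fm_x}\}$ for all $j$, then $\mld_x(X,\varphi)=\mld_x(X,\varphi')$.
\end{corollary}

\begin{proof}
The divisor $E$ given by the theorem has $\varphi_j(\ord_E)<l'$, so $\varphi'_j(\ord_E)=\varphi_j(\ord_E)$. This proves one inequality, and the other follows by symmetry.
\end{proof}

\begin{remark}\label{rmk:approx}
A nef order is a limit of orders of ideals with rational exponents, but the bound in Theorem \ref{thm:main} is not stable under a small change of exponents. On $\bA^2$, the ideal $(x,y^N)$ with exponent $1$ has minimal log discrepancy $1$ at the origin, computed by the ordinary blow-up. With exponent $1+1/(2N)$ the value is $1/2$, and a computing divisor has $a_E(\bA^2)\ge N+1$. Thus one has to use that the nef divisors are Cartier.
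\end{remark}

We shall use norms twice. For a finite field extension $F'/F$ and a finite subset $\fa$ of $F'$, let $\Nm\fa\subset F$ be the set of coefficients of the norm of $\sum_{a\in\fa}t_aa$, where the $t_a$ are indeterminates. For a valuation $w$ of $\bar{F}$, Gauss's lemma gives
\begin{align}\label{eqn:norm}
\min w(\Nm\fa)=\sum_{\sigma\colon F'\to\bar{F}}\min w(\sigma\fa).
\end{align}

\begin{lemma}\label{lem:affine}
Let $\varphi_j$ be nef orders on $X$ bounded above by a multiple of $\ord_{\fm_x}$. There is an \'etale morphism of germs $(X,x)\to(\bA^n,0)$ and there are nef orders on $\bA^n$ which agree with the $\varphi_j$ at the valuations with centre $0$ and vanish at all the others.
\end{lemma}

\begin{proof}
We may take $X$ affine, with a finite morphism to $\bA^n$ which is \'etale at $x$ and sends $x$ to $0$. Define $\tilde\varphi_j(w):=\sum_\sigma\varphi_j(w\circ\sigma)$ as in (\ref{eqn:norm}), extending $\varphi_j$ homogeneously to rational multiples of valuations. It is a nef order by Lemma \ref{lem:order}(\ref{itm:ideal}) and (\ref{eqn:norm}). If $w$ has centre $0$, then exactly one $w\circ\sigma$ has centre $x$. Otherwise none has.
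\end{proof}

\section{Nef divisors over a formal disc}\label{sec:disc}
In this section $O=k'[[\tau]]$ and $K=k'((\tau))$, where $k'$ is any algebraically closed extension of $k$. The valuation $\ord$ of $\bar{K}$ is normalised by $\ord\tau=1$. We set $P:=(\bP^1)^r$ and $H:=\cO_P(1,\ldots,1)$, and omit pull-backs from the notation.

A \textit{model} of $P_O$ is a normal integral scheme projective and birational over $P_O$. A divisor on it is \textit{vertical} if it is supported on the closed fibre. A line bundle is \textit{nef} if its restriction to the closed fibre is nef. A general point $\xi\in\bar{K}^r$ extends to a point of the model with values in the valuation ring of $\bar{K}$, so a Cartier divisor $D$ has an order $\ord_D(\xi)$. The function $\ord_D$ determines $D$ up to pull-back to a higher model.

We say that $D$, or $\ord_D$, is \textit{$N$-tame} if there exist an integer $1\le m\le N$ and non-empty finite sets $\fa,\fb$ of non-zero polynomials in $K[x_1,\ldots,x_r]$, of degree at most $N$ in each variable, such that
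\begin{align}\label{eqn:tame}
m\ord_D(\xi)=\min_{a\in\fa}\ord a(\xi)-\min_{b\in\fb}\ord b(\xi)
\end{align}
for general $\xi$. After multiplying by a common power of $\tau$, we regard $\fa,\fb$ as ideal sheaves on $P_O$, each generated by at most $(N+1)^r$ sections of $H^N$.

\begin{theorem}\label{thm:tame}
Fix $r\ge0$ and $d\ge1$. There exists an integer $N$ such that if $D$ is a vertical Cartier divisor on a model $\cY$ of $P_O$ and $H^d(-D)$ is nef, then $D$ is $N$-tame.
\end{theorem}

We use a variant of the generic limit in \cite{dFEM10}, \cite{dFM09}. Let $O_i=k_i[[\tau]]$ be a sequence of rings as above and $S$ a variety over $k$. A sequence $s_i\in S(O_i)$ is \textit{generic} if every proper closed subset of $S$ contains the image of $s_i$ for only finitely many $i$. By the noetherian property, any sequence of $O_i$-points of an affine space has a subsequence which is generic in some subvariety $S$. Applying this to coefficients, we see that ideals on $P_{O_i}$ generated in bounded degree are, along a subsequence, the pull-backs of one ideal on $P\times S$ by a generic sequence.

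For large $i$, a generic sequence lifts to any given proper birational model of $S$. It lifts to any given alteration of $S$ after extensions of the $O_i$ of bounded degree. The lifts are generic.

We prove the theorem by induction on $r$. The case $r=0$ is trivial. For $r\ge1$, write $P=B\times\bP^1$ with $B=(\bP^1)^{r-1}$, let $x$ be the last coordinate, and put $H_B:=\cO_B(1,\ldots,1)$ and $L:=H^d(-D)$.

The generic fibre of $\cY\to B_O$ is $\bP^1$. The stack of stable maps of genus zero to $\cY$ is proper over $O$ \cite{AO01}, \cite{BM96}. Hence this fibre extends to a family $\tilde\cC\to Y$ of stable maps $\tilde\cC\to\cY$ over a normal projective alteration $Y$ of $B_O$. We may assume that a finite group $G$ acts on $Y$ so that $Y/G$ is a model of $B_O$. The action lifts to $\tilde\cC$ over $\cY$, because the stack is separated and $Y$ is normal. All constructions below commute with replacing $Y$ by a larger alteration of this kind.

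The bundle $L$ is generated over $Y$, since it is nef on trees of rational curves. Let $\pi\colon\cC\to Y$ be the stabilisation of the map which it defines. Then $L$ descends to $\cC$, and a component of a fibre on which $L$ has degree zero contains at least three nodes. In particular a fibre has at most $2d$ components. For $h=3,4$, the bundle $\omega_{\cC/Y}\otimes L^h$ is ample on the fibres. It is therefore generated over $Y$, and
\begin{align*}
\cE_h:=\pi_*(\omega_{\cC/Y}\otimes L^h)
\end{align*}
is a vector bundle of rank $hd-1$ which commutes with base change.

\begin{lemma}\label{lem:nefE}
The bundle $\cE_h$ is nef on the closed fibre of $Y$.
\end{lemma}

\begin{proof}
Pull the family back to a smooth projective curve $T$ mapping to the closed fibre. After a finite base change, the total space is obtained by gluing families $S_\alpha\to T$ of nodal rational curves with smooth generic fibres, along sections $\sigma$. The residue sequence yields an exact sequence
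\begin{align*}
0\to\bigoplus_\alpha\pi_*(\omega_{S_\alpha/T}\otimes L^h)\to\cE_h|_T\to\bigoplus_\sigma\sigma^*L^h\to\bigoplus_\alpha R^1\pi_*(\omega_{S_\alpha/T}\otimes L^h).
\end{align*}

Suppose that $L$ has positive degree on the fibres of $S_\alpha$. Then the $R^1$ term is zero. For any ample bundle $\cA$ on $T$, the bundle $L^h\otimes\cA$ is nef and big on the canonical surface $S_\alpha$. The Kawamata--Viehweg vanishing theorem gives
\begin{align*}
H^1(T,\pi_*(\omega_{S_\alpha/T}\otimes L^h)\otimes\omega_T\otimes\cA)=0.
\end{align*}
By Serre duality, the direct image has no quotient line bundle of negative degree. The same holds after every finite base change, so it is nef.

If $L$ has degree zero on the fibres of $S_\alpha$, then it is the pull-back of a line bundle $L_\alpha$ on $T$. The direct image is zero and the $R^1$ term is $L_\alpha^h$. On each connected union of such $S_\alpha$, the bundles $L_\alpha$ and the adjacent $\sigma^*L$ are all identified, and the last map of the sequence is a constant matrix. Its kernel is thus a direct sum of nef line bundles of the form $\sigma^*L^h$. Hence $\cE_h|_T$ is an extension of nef bundles.
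\end{proof}

\begin{lemma}\label{lem:inertia}
Put $N_0:=(2d)!\,d!$. If $g\in G$ fixes a closed point $y\in Y$, then $g^{N_0}$ acts trivially on the fibre of $\cE_h$ at $y$.
\end{lemma}

\begin{proof}
The power $g^{(2d)!}$ preserves each component of $\cC_y$, and so each node. It is therefore trivial on the components where $L$ has degree zero. Any other component corresponds to a component of $\tilde\cC_y$ which maps to its image in $\cY$ with degree at most $d$, and $g$ commutes with this map. Hence $g^{N_0}$ is the identity of $\cC_y$. It acts on $L|_{\cC_y}$ by a scalar, which is one because $L$ comes from $\cY$.
\end{proof}

Set $\Lambda_h:=\cE_h\otimes H_B^{-hd}$. Since $D$ is vertical, $\cC_K=Y_K\times\bP^1$, and $\Lambda_h|_{Y_K}$ has the basis $x^jdx$ for $0\le j\le hd-2$. We regard $\Lambda_h$ as a sheaf of polynomials in $x$, filtered by degree. After an equivariant blow-up of $Y$, this is a filtration by subbundles. The leading coefficient identifies its $j$-th graded piece with $\cO_Y(-\Delta_{hj})$, where $\Delta_{hj}$ is a vertical $G$-invariant Cartier divisor.

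\begin{lemma}\label{lem:diagonal}
The divisor $N_0\Delta_{hj}$ is the pull-back of an $N_1$-tame Cartier divisor on $Y/G$, where $N_1$ depends only on $r$ and $d$.
\end{lemma}

\begin{proof}
An equivariant vector bundle descends to the quotient if the stabilisers of closed points act trivially on its fibres. Thus $N_0\Delta_{hj}$ descends by Lemma \ref{lem:inertia}. The line bundle
\begin{align*}
H_B^{(hd-1-j)hd}\Bigl(-\sum_{j'\ge j}\Delta_{hj'}\Bigr)
\end{align*}
is the determinant of a quotient of $\cE_h$, so it is nef by Lemma \ref{lem:nefE}. The inductive hypothesis applies to $N_0\sum_{j'\ge j}\Delta_{hj'}$, and we take differences.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:tame}}]
Suppose that there is a sequence of divisors $D_i$ over $O_i$ as in the theorem such that $D_i$ is not $i$-tame. We carry out the above construction for each $i$, and suppress $i$ where possible.

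By Lemma \ref{lem:diagonal}, after passing to a subsequence, there are an integer $m$, ideals $\fa_{hj},\fb_{hj}$ on some $B\times S$ and a generic sequence $s_i$ such that $m\Delta_{hj}$ is the difference of the divisors defined by the pull-backs of $\fa_{hj}$ and $\fb_{hj}$. Blow up these ideals, and normalise in a finite field extension containing $m$-th roots of the local equations of the differences. The differences then become $mD_{hj}$ with Cartier divisors $D_{hj}$.

We apply weak semistable reduction \cite[Theorem 0.3]{AK00}, after compactifying $S$ and taking the Stein factorisation. We obtain an alteration $S'$ of $S$ and an alteration $B'$ of $B\times S'$ carrying the $D_{hj}$, such that $B'\to S'$ is projective, flat and toroidal, with reduced fibres and geometrically integral generic fibre. Fix a line bundle $\cA$ on $B'$ such that every $\cA(-D_{hj})$ is generated over $S'$ and has no higher direct images.

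Lift $s_i$ to $S'(O'_i)$, where $O'_i/O_i$ has bounded degree, and let $K'_i$ be the fraction field of $O'_i$. For large $i$, the scheme $B'_i:=B'\times_{S'}\Spec O'_i$ is an alteration of $B_{O_i}$. It is toroidal, as in \cite[Section 6]{AK00}, and so has rational singularities. By flatness, $\cA(-D_{hj})$ is globally generated on $B'_i$ and its $H^1$ vanishes.

Enlarge $Y$ so that it dominates $B'_i$, and let $G'\subset G$ be the Galois group over $B'_i$. The graded pieces of $\Lambda_h$ are the pull-backs of the $\cO(-D_{hj})$. Hence the stabilisers in $G'$ act unipotently on the fibres of $\Lambda_h$, and therefore trivially. So $\Lambda_h$ descends with its filtration to $Y/G'$. Pull it back to a resolution $W$ of $Y/G'$. As $W\to B'_i$ is birational,
\begin{align*}
H^1(W,\cA(-D_{hj}))=H^1(B'_i,\cA(-D_{hj}))=0.
\end{align*}
Thus $\Lambda_h\otimes\cA$ is an iterated extension of globally generated bundles without $H^1$, and is itself globally generated on $W$.

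Its sections are polynomials in $x$ whose coefficients are sections of $\cA$ on the generic fibre of $B'_i$. Fix a basis $a_1,\ldots,a_p$ of the sections of $\cA$ on the generic fibre of $B'\to S'$. For large $i$, it specialises to a basis over $K'_i$. Dividing a finite set of generating sections of $\Lambda_h\otimes\cA$ by $a_1$, we obtain a finite set $\ff_h$ of $K'_i$-linear combinations of the fixed rational functions
\begin{align}\label{eqn:fixed}
x^ja_\nu/a_1\qquad(0\le j\le4d-2,\ 1\le\nu\le p).
\end{align}

Since $\omega_{\cC/Y}\otimes L^h$ is generated by $\cE_h$, at a general point $(b',x)$ of $B'_i\times\bP^1$ lying over $(b,x)\in P(\bar{K}_i)$ we have
\begin{align*}
\min_{f\in\ff_h}\ord f(b',x)=h\bigl(\ord_{D_i}(b,x)+d\min\{0,\ord x\}\bigr)+\theta(b',x).
\end{align*}
Here $\theta$ accounts for the orders of $dx$ and $a_1$, and does not depend on $h$. Subtract the equality for $h=3$ from that for $h=4$, and sum over all $b'$ above $b$. By (\ref{eqn:norm}), a bounded positive multiple of $\ord_{D_i}+d\min\{0,\ord x\}$ equals
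\begin{align*}
\min\ord(\Nm\ff_4)-\min\ord(\Nm\ff_3).
\end{align*}

The norm to $P\times S'$ of the universal linear combination of (\ref{eqn:fixed}) is one fixed polynomial whose coefficients are rational functions on $P\times S'$. Moreover $K'_i/K_i$ has bounded degree. Hence $\Nm\ff_h$ consists of quotients of polynomials of bounded degree with a common denominator. So $D_i$ is $N$-tame for some $N$ independent of $i$, which is a contradiction.
\end{proof}

\section{Smooth case}\label{sec:smooth}
We deduce Theorem \ref{thm:main} from the following statement. Let $\fm$ be the ideal of $0\in\bA^n$.

\begin{proposition}\label{prp:lower}
For $i\ge1$, let $\varphi_i=\sum_{j=1}^Je_{ij}\varphi_{ij}$, where each $\varphi_{ij}$ is a nef order on $\bA^n$ vanishing at the valuations whose centre is not $0$. Suppose that $(\bA^n,\varphi_i)$ is lc and that, for each $j$, the sequence $e_{ij}$ is positive and non-decreasing with finite limit $e_j$. Let $v_i$ be divisorial valuations with centre $0$ such that
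\begin{align*}
a_{v_i}(\bA^n,\varphi_i)\le n,\qquad A_i:=A(v_i)\to\infty.
\end{align*}
Then for some $i$ there is a divisorial valuation $w$ with centre $0$ such that
\begin{align}\label{eqn:better}
A(w)<A_i,\qquad a_w(\bA^n,\varphi_i)\le a_{v_i}(\bA^n,\varphi_i).
\end{align}
\end{proposition}

\begin{remark}\label{rmk:truncate}
In seeking $w$, we may replace $\varphi_{ij}$ with a smaller nef order which has the same value at $v_i$. This preserves the hypotheses, and (\ref{eqn:better}) for the new functions implies it for the old ones.
\end{remark}

\begin{proof}[Proof of Theorem \textup{\ref{thm:main}} from Proposition \textup{\ref{prp:lower}}]
Suppose that the theorem fails. Take a sequence of counterexamples $(X_i,\varphi_i)$, and for each one a computing divisor $E_i$ with $a_{E_i}(X_i)$ minimal, so that $a_{E_i}(X_i)\to\infty$. Put $v_i:=\ord_{E_i}$. It suffices to find $w$ as in (\ref{eqn:better}) on $X_i$, because the prime divisor underlying $w$ then contradicts the choice of $E_i$.

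By Remark \ref{rmk:truncate} we may drop the $\varphi_{ij}$ which vanish at $v_i$. Lemma \ref{lem:order}(\ref{itm:positive}), applied to the blow-up of the point, then gives $\sum_je_{ij}\le n$. Along a subsequence, the number of terms is therefore constant and the coefficients are non-decreasing and bounded. Replace $\varphi_{ij}$ with its minimum with $\varphi_{ij}(v_i)$ times the order of the maximal ideal, and apply Lemma \ref{lem:affine}. The proposition now applies.
\end{proof}

The rest of the paper proves the proposition. We assume that there is no $w$ as in (\ref{eqn:better}), and pass to subsequences freely.

The arc space $J_\infty\bA^n$ is the spectrum of a polynomial ring in infinitely many variables. The \textit{codimension} of a point is the height of its prime ideal. The points of finite codimension are the generic points of irreducible closed cylinders. We need the following facts from \cite{ELM04}. If $\gamma$ has finite codimension and its centre is not the generic point, then $\ord_\gamma$ is a divisorial valuation and
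\begin{align}\label{eqn:ELM}
A(\ord_\gamma)\le\codim\gamma.
\end{align}
Every divisorial valuation is of this form for its \textit{generic arc}, which attains equality and whose closure is invariant under reparametrisation.

For a point $\gamma=(z,\xi)$ of $J_\infty(\bA^s\times\bA^r)$, additivity of heights gives $\codim\gamma=\codim z+\codim_z\xi$. Here $\codim_z$ is the codimension in the fibre over $z$, which is unchanged if we pass to the algebraic closure of the residue field of $z$.

We begin by choosing the directions in which $v_i$ is large.

\begin{lemma}\label{lem:coordinates}
After linear changes of coordinates, there are a decomposition $\bA^n=\bA^s\times\bA^r$ with coordinates $z$ and $x_1,\ldots,x_r$, and constants $\varepsilon>0$ and $d_0\ge1$, with the following properties.
\begin{enumerate}
\item\label{itm:monic}
For $1\le\nu\le r$, there is a monic polynomial $p_{i\nu}\in k[z][x_\nu]$ of degree $d_0$ such that $p_{i\nu}(0,x_\nu)=x_\nu^{d_0}$ and $v_i(p_{i\nu})\ge\varepsilon A_i$.
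\item\label{itm:small}
If non-zero $g_i\in k[z]$ have bounded multiplicity at $0$, then $v_i(g_i)=o(A_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the largest $r$ for which (\ref{itm:monic}) can be achieved along a subsequence. Suppose that (\ref{itm:small}) fails. After a linear change of $z=(z',z_s)$, Weierstrass preparation replaces $g_i$ with a distinguished polynomial in $k[[z']][z_s]$ of bounded degree. Its resultant with $p_{i\nu}$ with respect to $z_s$ is a distinguished polynomial in $k[[z']][x_\nu]$ of bounded degree, and lies in the ideal $(g_i,p_{i\nu})$. Truncate the coefficients of all these polynomials at a sufficiently high order, and take powers to equalise the degrees. This achieves (\ref{itm:monic}) for $r+1$, a contradiction.
\end{proof}

Set $\fp_i:=(p_{i1},\ldots,p_{ir})$. Log canonicity gives $\varphi_{ij}(v_i)\le A_i/e_{1j}$. By Remark \ref{rmk:truncate} and Lemma \ref{lem:order}(\ref{itm:min}), we may thus assume that
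\begin{align}\label{eqn:bound}
\varphi_{ij}\le N\ord_{\fp_i}
\end{align}
for an integer $N$ independent of $i$. Let $(z_i,\xi_i)$ be the generic arc of $v_i$ and put $b_i:=\codim z_i$. We estimate $b_i$ by a fibre product argument in the manner of Viehweg \cite{V83}.

\begin{lemma}\label{lem:base}
$b_i=o(A_i)$. In particular $r\ge1$.
\end{lemma}

\begin{proof}
We may assume $s\ge1$. Fix $i$. Choose positive rational numbers $e'_j$ slightly smaller than $e_{ij}$, and then a large $q$. Lemma \ref{lem:order}(\ref{itm:ideal}) provides an ideal $\fc$ and a number $c$, the inverse of an integer, such that $c\ord_\fc=\sum_je'_j(\varphi_{ij}+q^{-1}\ord_{\fd_j})$. With these choices,
\begin{align}\label{eqn:c}
(\bA^n,\fc^c)\text{ is lc},\qquad A_i-cv_i(\fc)\le n+1.
\end{align}
Fix an integer $N'\ge N\sum_je_j$. By (\ref{eqn:bound}), we may add $\fp_i^{N'/c}$ and a high power of $\fm$ to $\fc$ while keeping (\ref{eqn:c}).

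Let $\fc_1,\fc_2$ be the two pull-backs of $\fc$ to $\bA^s\times\bA^r\times\bA^r$, and let $\cJ$ be the multiplier ideal of $(\fc_1+\fc_2)^{2c}$. It contains both pull-backs of every $p_{i\nu}^{2N'}$. Hence $Q:=\cO/\cJ$ is generated over $k[z]$ by $C:=(2N'd_0)^{2r}$ elements.

Take a general line $\ell\subset\bA^s$ through $0$, with coordinate $t$. Blow up $0\in\bA^s$, and restrict the crepant pull-back of $(\bA^n,\fc^c)$ to a general fibre over $\bP^{s-1}$. By Bertini's theorem, every divisorial valuation $u$ on $\ell\times\bA^r$ satisfies
\begin{align}\label{eqn:line}
A(u)\ge cu(\fc)-(s-1)u(t).
\end{align}

Let $F$ be a divisor over $\ell\times\bA^r\times\bA^r$ with centre $0$, and put $e:=\ord_Ft$. Its generic arc projects to a point of $J_\infty\ell$ of codimension $e$, by the invariance under reparametrisation. Let $h_1,h_2$ be the codimensions of its two projections to $J_\infty(\ell\times\bA^r)$. Comparing codimensions in the fibres over $J_\infty\ell$, we get $A(\ord_F)-e\ge(h_1-e)+(h_2-e)$. With (\ref{eqn:ELM}) and (\ref{eqn:line}), this gives
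\begin{align*}
A(\ord_F)\ge2c\ord_F(\fc_1+\fc_2)-(2s-1)e.
\end{align*}
Thus $t^{2s}$ belongs to the multiplier ideal of $(\fc_1+\fc_2)^{2c}$ restricted to $\ell\times\bA^r\times\bA^r$. By the restriction theorem \cite[Section 9.5.A]{L04}, $t^{2s}$ annihilates $Q\otimes_{k[z]}k[t]$, which therefore has length at most $2sC$. The zeroth Fitting ideal of $Q$ commutes with base change and annihilates $Q$. So there is $g_i\in\cJ\cap k[z]$ of multiplicity at most $2sC$ at $0$.

On the other hand, a generic point of the fibre product of two copies of $(z_i,\xi_i)$ over $z_i$ has codimension $2A_i-b_i$, and its valuation restricts to $v_i$ on both factors. From $g_i\in\cJ$, (\ref{eqn:ELM}) and (\ref{eqn:c}) we obtain
\begin{align*}
v_i(g_i)>2cv_i(\fc)-(2A_i-b_i)\ge b_i-2(n+1).
\end{align*}
The lemma follows from Lemma \ref{lem:coordinates}(\ref{itm:small}).
\end{proof}

Let $k_i$ be the algebraic closure of the residue field of $z_i$, and $O_i:=k_i[[\tau]]$. The arc $z_i\colon\Spec O_i\to\bA^s$ is dominant. The divisor defining $\varphi_{ij}$ is supported over $0$, so it extends by zero to a model of $\bA^s\times P$. Pull it back by $z_i$ to a model of $P_{O_i}$, and take its minimum with $\varphi_{ij}(v_i)\divi\tau$ on a higher model. We obtain an effective vertical Cartier divisor $D_{ij}$. For a point $\xi$ of finite codimension in $J_\infty\bA^r_{k_i}$, we have
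\begin{align}\label{eqn:slice}
\varphi_{ij}(\ord_{(z_i,\xi)})\ge\ord_{D_{ij}}(\xi),\qquad\text{with equality for }\xi=\xi_i.
\end{align}

\begin{lemma}\label{lem:nef}
Put $d:=Nd_0$. Then $H^d(-D_{ij})$ is nef.
\end{lemma}

\begin{proof}
Let $D$ be the divisor before taking the minimum. As in Lemma \ref{lem:order}(\ref{itm:min}), it suffices to treat $D$. On a curve contracted in $P_{O_i}$, the bundle $H^d(-D)$ has non-negative degree because $\varphi_{ij}$ is a nef order.

We may assume that $\fp_i^N$, homogenised on $P_{O_i}$, defines a Cartier divisor $D'$. Then $D\le D'$ by (\ref{eqn:bound}), and $H^d(-D')$ is globally generated. The support of $D'$ meets the closed fibre only over the origin. So any other curve $\Gamma$ of the closed fibre is not contained in it, and $H^d(-D)\cdot\Gamma\ge H^d(-D')\cdot\Gamma\ge0$.
\end{proof}

We now apply Theorem \ref{thm:tame}. It provides an integer $m$, a variety $S$, a generic sequence $s_i\in S(O_i)$ and non-zero ideals $\fa_j,\fb_j$ on $P\times S$ whose pull-backs by $s_i$ satisfy (\ref{eqn:tame}) for $D_{ij}$. Since $D_{ij}$ is effective, we may replace $\fb_j$ with $\fa_j+\fb_j$. Let $\cX_0$ be the blow-up of $P\times S$ along $\prod_j\fa_j\fb_j$, with exceptional Cartier divisor $\Theta$. On it, the divisor of $\fa_j$ minus that of $\fb_j$ is an \textit{effective} Cartier divisor $\Phi_j$.

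By flattening \cite{RG71}, we may assume that $\cX_0$ is flat over $S$. We then apply weak toroidalisation \cite[Theorem 2.1]{AK00}, \cite[Theorem 1.1]{ADK13}. After replacing $S$ with a smooth birational model and $\cX_0$ with its base change, we obtain a projective birational morphism $\cX\to\cX_0$ from a smooth variety such that:
\begin{itemize}
\item
$\cX\to S$ is toroidal, hence log smooth, with respect to simple normal crossing divisors $E=\sum_\alpha E_\alpha$ on $\cX$ and $E_S$ on $S$;
\item
$\Theta$ is supported on $E$, and $\cX\setminus E\to P\times S$ is an open immersion.
\end{itemize}
We shrink $\cX$ to the inverse image of $\bA^r\times S$. The form $dx_1\wedge\cdots\wedge dx_r$ is a section of the relative log canonical bundle of $\cX/S$, with divisor $\sum_\alpha\kappa_\alpha E_\alpha$, where $\kappa_\alpha\ge0$. We write $m^{-1}\Phi_j=\sum_\alpha\mu_{j\alpha}E_\alpha$ on $\cX$. For a vector $\omega=(\omega_\alpha)$ of non-negative integers, we set
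\begin{align*}
\kappa(\omega):=\sum_\alpha\kappa_\alpha\omega_\alpha,\qquad\mu_j(\omega):=\sum_\alpha\mu_{j\alpha}\omega_\alpha.
\end{align*}
An arc on $\cX$ has \textit{type} $\omega$ if it has order $\omega_\alpha$ along each $E_\alpha$.

\begin{lemma}\label{lem:chart}
Let $O=k'[[\tau]]$ and $\sigma\in S(O)$. The arcs $\xi$ on $\bA^r_{k'}$ such that $(\xi,\sigma)$ lifts to an arc of type $\omega$ form a finite, possibly empty, union of irreducible cylinders of codimension $\kappa(\omega)$.
\end{lemma}

\begin{proof}
We work on an open subset $V$ of $\cX_{k'}$ which meets only the $E_\alpha$ with $\omega_\alpha>0$, and on which these have equations $y_\alpha$ forming part of a system of \'etale coordinates. Let $V^\omega$ be obtained from $V_O$ by adjoining units $\eta_\alpha$ with $y_\alpha=\tau^{\omega_\alpha}\eta_\alpha$. It is smooth over $O$, its arcs over $O$ are the arcs of type $\omega$ on $V$, and $\Omega_{V^\omega/O}$ is the pull-back of $\Omega_V(\log E)$.

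If there is an arc of type $\omega$ over $\sigma$, make the same construction locally on $S$, using the orders of $\sigma$ along the components of $E_S$. The induced morphism from $V^\omega$ to the resulting scheme is smooth, since its differential is the logarithmic differential of $\cX\to S$. Its fibre $\cU$ over $\sigma$ is thus smooth over $O$. The morphism $\cU\to\bA^r_O$ is an open immersion on the generic fibre, and its Jacobian is $\tau^{\kappa(\omega)}$ times a unit. By the change of variables theorem \cite{CNS18}, the arcs through each connected component of the closed fibre of $\cU$ map onto an irreducible cylinder of codimension $\kappa(\omega)$.
\end{proof}

For large $i$, the arc $(\xi_i,s_i)$ has its generic point in $\cX\setminus E$. Indeed, $s_i$ is generic, and $\xi_i$ has finite codimension over $k_i$. Hence it lifts to an arc on $\cX$ of some type $\omega_i$. By Lemma \ref{lem:chart} and (\ref{eqn:slice}),
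\begin{align}\label{eqn:omega}
b_i+\kappa(\omega_i)\le A_i,\qquad\mu_j(\omega_i)=\varphi_{ij}(v_i).
\end{align}

An arc of smaller type need not exist over $s_i$. The next lemma shows that we nevertheless get the numerical consequence which such an arc would have.

\begin{lemma}\label{lem:deform}
Let $i$ be large. Let $\omega$ be either $\omega_i$, or the vector obtained from $\omega_i$ by subtracting one from an entry $\omega_{i\alpha}\ge2$. Then there is a point $\xi$ of $J_\infty\bA^r_{k_i}$ such that
\begin{align*}
\codim\xi\le\kappa(\omega),\qquad\ord_{D_{ij}}(\xi)\ge\mu_j(\omega)\quad\text{for all }j.
\end{align*}
\end{lemma}

\begin{proof}
The first case is Lemma \ref{lem:chart}. For the second, we extend the ground field to $k_i$, and let $o\in S$ be the centre of $s_i$.

The scheme $\cX_0\times_S\Spec O_i$ is flat over $O_i$ with integral generic fibre, so it is integral and birational to $P_{O_i}$. On a model which dominates it, $\Phi_j$ pulls back to $mD_{ij}$. By Lemma \ref{lem:nef}, $H^{md}(-\Phi_j)$ is therefore nef on the whole fibre of $\cX_0$ over $o$. Fix $e$ such that $H^e(-\Theta)$ is ample over $S$. For every positive integer $q$, the bundle $H^{qmd+e}(-q\Phi_j-\Theta)$ is then ample over a neighbourhood of $o$. Since $P\times S$ is normal, there are an integer $l\ge1$ and ideals $\fc_j$ of $\cO_{S,o}[x_1,\ldots,x_r]$ such that
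\begin{align}\label{eqn:cj}
\fc_j\cO_\cX=\cO_\cX(-l(q\Phi_j+\Theta))
\end{align}
over $\Spec\cO_{S,o}$.

By Lemma \ref{lem:chart}, there is $\gamma\in\cX(O_i)$ of type $\omega_i$ over $s_i$. Choose regular parameters at its centre which include equations of the components of $E$ through it, and let $y_\alpha$ be that of $E_\alpha$. Define $\gamma_\lambda$ by replacing the series $y_\alpha(\gamma)$ with
\begin{align*}
y_\alpha(\gamma)\cdot\frac{\tau-\lambda}{\tau}
\end{align*}
and keeping the other parameters. The new series lies in $\tau k_i[\lambda][[\tau]]$, because $\omega_{i\alpha}\ge2$. So $\gamma_\lambda$ is a family of arcs with fixed centre, parametrised by $\lambda\in\bA^1$. We have $\gamma_0=\gamma$, and $\gamma_\lambda$ has type $\omega$ for $\lambda\neq0$. Let $(\zeta_\lambda,\sigma_\lambda)$ be its image in $\bA^r\times S$, so that $\sigma_0=s_i$.

For large $M$, the congruences
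\begin{align*}
\fc_j(\xi,\sigma_\lambda)\equiv0\pmod{\tau^{lqm\mu_j(\omega)}}\qquad(1\le j\le J)
\end{align*}
define a closed subscheme $Z$ of $J_M\bA^r\times\bA^1$, where $J_M$ denotes the scheme of $M$-jets. By (\ref{eqn:cj}), the truncation of $\zeta_\lambda$ is a section of $Z\to\bA^1$. For $\lambda\neq0$, Lemma \ref{lem:chart} applied to $\sigma_\lambda$ shows that $Z_\lambda$ has codimension at most $\kappa(\omega)$ at this section. By the upper semi-continuity of fibre dimension, the same holds for $Z_0$.

Hence for each $q$ there is a point $\xi$ of codimension at most $\kappa(\omega)$ such that
\begin{align*}
qm\ord_{D_{ij}}(\xi)+\ord_\Theta(\xi,s_i)\ge qm\mu_j(\omega)\quad\text{for all }j.
\end{align*}
The term $\ord_\Theta(\xi,s_i)$ is the order at $\xi$ of a fixed non-zero ideal of $O_i[x_1,\ldots,x_r]$. It is bounded independently of $q$, because the codimension of the locus where this order is at least $M'$ tends to infinity with $M'$. As $m\ord_{D_{ij}}(\xi)$ and $m\mu_j(\omega)$ are integers, any sufficiently large $q$ gives the lemma.
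\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{prp:lower}}]
Let $\omega$ and $\xi$ be as in Lemma \ref{lem:deform}, and put $w:=\ord_{(z_i,\xi)}$. By (\ref{eqn:omega}), the sum $\sum_je_{ij}\mu_j(\omega)$ differs from $\varphi_i(v_i)\ge A_i-n$ by a bounded amount, so it is positive for large $i$. By (\ref{eqn:slice}), some $\varphi_{ij}(w)$ is then positive, and $w$ has centre $0$. With (\ref{eqn:ELM}) we obtain
\begin{align}\label{eqn:w}
A(w)\le b_i+\kappa(\omega),\qquad\varphi_{ij}(w)\ge\mu_j(\omega).
\end{align}

Take first $\omega=\omega_i$. If the inequality in (\ref{eqn:omega}) were strict, then $w$ would satisfy (\ref{eqn:better}). So $\kappa(\omega_i)=A_i-b_i$. Put
\begin{align*}
\beta_\alpha:=\kappa_\alpha-\sum_je_j\mu_{j\alpha}.
\end{align*}
By Lemma \ref{lem:base} and $\varphi_{ij}(v_i)=O(A_i)$, we have $\kappa(\omega_i)=A_i-o(A_i)$ and
\begin{align}\label{eqn:beta}
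\sum_\alpha\beta_\alpha\omega_{i\alpha}=a_{v_i}(\bA^n,\varphi_i)-b_i-\sum_j(e_j-e_{ij})\varphi_{ij}(v_i)=o(A_i).
\end{align}

Call an index $\alpha$ \textit{good} if $\kappa_\alpha>0$ and $\beta_\alpha\ge0$. Since $\beta_\alpha\le\kappa_\alpha$, there is $\delta>0$ such that $\beta_\alpha+\delta\kappa_\alpha\le0$ for every $\alpha$ which is not good. By (\ref{eqn:beta}), the sum $\sum_\alpha(\beta_\alpha+\delta\kappa_\alpha)\omega_{i\alpha}$ tends to infinity. Hence for large $i$ some good $\alpha$ has $\omega_{i\alpha}\ge2$.

Subtract one from this entry and apply (\ref{eqn:w}). We get $A(w)\le A_i-\kappa_\alpha<A_i$. Moreover, by $e_{ij}\le e_j$ and $\mu_{j\alpha}\ge0$,
\begin{align*}
a_w(\bA^n,\varphi_i)&\le a_{v_i}(\bA^n,\varphi_i)-\kappa_\alpha+\sum_je_{ij}\mu_{j\alpha}\\
&\le a_{v_i}(\bA^n,\varphi_i)-\beta_\alpha\le a_{v_i}(\bA^n,\varphi_i).
\end{align*}
Thus $w$ satisfies (\ref{eqn:better}), contrary to our assumption.
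\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\end{document}
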